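\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bK}{\mathbb K}
\newcommand{\co}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ini}{in}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\begin{document}

\title[On degenerations of Fano complete intersections]{On degenerations of Fano complete intersections in residue characteristic $p$}
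\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 14M22 14G17 14E18}

\begin{abstract}
For a proper scheme over a DVR of residue characteristic $p$ whose generic fibre is cut out in $\bP^n$ by forms of total degree at most $n$, we show that the special fibre contains a geometrically irreducible subvariety all of whose proper birational models are rationally chain connected. For such generic fibres, this is an analogue in equal and mixed characteristic of a theorem of Hogadi and Xu. The dimension, the singularities and the residue field are arbitrary. An example shows that one cannot ask for a separably rationally connected subvariety.
\end{abstract}

\maketitle

\section{\bf Introduction}

\subsection{} Let $R$ be a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $k$. A proper variety over $\bar k$ is {\em rationally chain connected} if, over an uncountable algebraically closed extension of $\bar k$, any two general points are joined by a chain of rational curves \cite[IV.3]{kol96}. For singular varieties this is a weak condition, since it holds for every cone. We therefore use a birational version.

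A geometrically irreducible $k$-variety $Z$ is {\em birationally chain connected} if every proper variety birational to $\bar Z:=(Z_{\bar k})_{red}$ is rationally chain connected. By Chow's lemma and passage to closures of graphs, it is the same to ask this of every projective variety that is rationally dominated by $\bar Z$. In characteristic $0$ the condition is equivalent to rational connectedness \cite[IV.3.10]{kol96}.

\begin{question}\label{question}
Let $\cX$ be a proper flat $R$-scheme whose generic fibre is smooth and either Fano or separably rationally connected. Does $\cX_k$ contain a geometrically irreducible subvariety which is rationally connected in a suitable sense?
\end{question}

In characteristic $0$ the question was raised by Koll\'ar \cite{kol07}, who found a geometrically irreducible subvariety in the Fano case. Hogadi and Xu \cite{hx} then found a rationally connected one. Both proofs use resolution of singularities and vanishing theorems.

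In residue characteristic $p$, a statement of this kind is suggested in \cite[7.9]{ct}, and the question is recorded as open in \cite[\S1.2]{kartas}. If $k$ contains $\bar{\mathbb F}_p$, geometrically irreducible subvarieties are provided by Denef, Jarden and Lewis \cite{djl} for hypersurfaces and by Starr \cite{starr} for separably rationally connected generic fibres. For finite $k$ there is the work of Esnault and Xu \cite{ex} on rational points. The closest result we know on rational connectedness is due to Bernasconi and Filipazzi \cite[\S4]{bf}. It concerns fibres of Fano type contractions of threefolds over perfect fields of characteristic $p>5$.

\subsection{} In what follows $k$ has characteristic $p>0$, and $K$ may have characteristic $0$ or $p$. Our main result is the following.

\begin{theorem}\label{main}
Let $X\subseteq\bP^n_K$ be the reduced zero locus of forms $f_1,\dots,f_r$ of degrees $d_i\geq1$ with $d_1+\dots+d_r\leq n$. Let $\cX$ be a proper $R$-scheme with a $K$-morphism $X\to\cX_K$, for instance any proper model of $X$. Then $\cX_k$ contains a closed $k$-subvariety which is geometrically irreducible and birationally chain connected.
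\end{theorem}

For the constant family over $k[[\pi]]$ we get:

\begin{cor}\label{constant}
Over any field of characteristic $p$, the zero locus in $\bP^n$ of forms of total degree at most $n$ contains a closed subvariety which is geometrically irreducible and birationally chain connected.
\end{cor}

Geometric irreducibility alone gives a rational point over a perfect pseudo algebraically closed field, as asked by Ax \cite{ax}. Our concern here is the additional chain connectedness. Theorem \ref{main} answers Question \ref{question} in this sense for all Fano complete intersections. We do not treat other generic fibres, and we do not show that the chains can be replaced by irreducible curves. Separable rational connectedness cannot be achieved, even for perfect $k$ (Remark \ref{example}).

The subvariety will be the centre of a valuation. Suppose that $R$ is complete and $k$ is perfect. Let $R^{ur}$ be the union of the finite unramified extensions of $R$, and normalize $\val(\pi)=1$. Let $H$ be the set of nonzero forms of positive degree in $R^{ur}[x_0,\dots,x_n]$. The group $G:=\Gal(\bar k/k)$ acts on $H$ with finite orbits. By a {\em valuation} we mean a function $v:H\to\br_{\geq0}$, extended by $v(0)=\infty$, such that
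\[ v(gh)=v(g)+v(h),\qquad v(cg)=\val(c)+v(g)\quad(c\in R^{ur}),\]
and $v(g+h)\geq\min(v(g),v(h))$ when $\deg g=\deg h$.

Let $g=(g_0,\dots,g_m)$ be a tuple of elements of $H$ of the same degree, and put $\gamma=\min_jv(g_j)$. The reductions of the forms $h\in R^{ur}[y_0,\dots,y_m]$ of positive degree with $v(h(g))>\gamma\deg h$ span a homogeneous prime ideal which does not contain all the $y_j$. Its zero locus $Z_v(g)\subseteq\bP^m_{\bar k}$ is a {\em centre} of $v$.

\begin{prop}\label{valuation}
Assume that $R$ is complete and $k$ is perfect. Let $f_1,\dots,f_r\in R[x_0,\dots,x_n]$ be nonzero forms of degrees $d_i\geq1$ with $\sum d_i\leq n$, and let $M>0$. There is a valuation $v$ such that
\begin{enumerate}
\item $v$ is $G$-invariant;
\item $\min_iv(x_i)=0$, and $v(f_i)\geq M$ for all $i$;
\item every centre $Z_v(g)$ is rationally chain connected.
\end{enumerate}
\end{prop}

We construct $v$ as a limit of valuations attached to cylinders in spaces of integral points. Using the codimension of a cylinder as a log discrepancy is due to Ein, Lazarsfeld and Musta\c{t}\u{a} \cite{elm}, and in characteristic $p$ to Zhu \cite{zhu}. The main operation lets a split quadratic algebra degenerate to a ramified one, and is modelled on the fusion of Beilinson and Drinfeld \cite{bd}. It yields a convexity statement, from which we get invariance; convexity plays a similar role in \cite{xz}. The same degeneration produces the rational curves, in the spirit of Mori's bend and break \cite{mori}.

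Section \ref{prelim} collects the facts on cylinders that we need. Parts (1) and (2) of Proposition \ref{valuation} are proved in section \ref{construction}. Part (3) and Theorem \ref{main} are proved in section \ref{chains}.

\section{\bf Preliminaries on cylinders and polynomial maps}\label{prelim}

Until section \ref{general} we keep the hypotheses of Proposition \ref{valuation}, and we put $N=n+1$. Fix an uncountable algebraically closed field $\Omega\supseteq\bar k$. Let $\breve K$ be the fraction field of the complete DVR $R\hat\otimes_{W(k)}W(\Omega)$. Let $\bK$ be an algebraic closure of $\breve K$, and $\bar K\subseteq\bK$ the algebraic closure of $K$. The letter $L$ denotes a finite extension of $\breve K$ in $\bK$, with uniformizer $\tau$ and ramification index $e$.

For a perfect $\Omega$-algebra $\Lambda$, let $W_L(\Lambda)$ be the $\tau$-adic completion of $W(\Lambda)\otimes_{W(\Omega)}\co_L$. In equal characteristic this is $\Lambda[[\tau]]$. Each element is uniquely of the form $\sum[c_i]\tau^i$, and we call the $c_i\in\Lambda$ its {\em digits}. The digits identify
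\[ J_\ell:=(\co_L/\tau^\ell)^N \]
with the $\Omega$-points of the perfection of $\bA^{N\ell}$. Polynomial maps over $\co_L$ induce morphisms of these perfect schemes. Perfection does not change the Zariski topology, so the usual dimension theory applies.

A {\em cylinder} over $L$ is the inverse image $C\subseteq\co_L^N$ of an irreducible closed subset of some $J_\ell$ which is stable under multiplication by all $[c]$, $c\in\Omega$. In particular $0\in C$. We may always increase the {\em level} $\ell$, and we also write $C$ for its image in $J_\ell$. For $g\in H$ put
\[ \ord_C(g)=\min_{\varphi\in C}\ord_\tau g(\varphi),\qquad v_C(g)=\frac{\ord_C(g)}e,\qquad a(C)=\frac{\codim C}e.\]
The minimum is finite, and it is attained on a dense open subset of $C$ at every sufficiently large level. Hence $v_C$ is a valuation. Every element of $G$ extends to $\Omega$ and then to $\bK$. So the set of pairs $(v_C,a(C))$, for all $L$ and $C$, is stable under $G$.

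\begin{lemma}\label{bound}
Let $g\in H$ have degree $d$, and let $b$ be the least valuation of its coefficients. Then $v_C(g)\leq b+d\,a(C)$ for every cylinder $C$.
\end{lemma}

\begin{proof}
We may assume that $b=0$ and, after a linear change of variables over $\co_L$, that the coefficient of $x_0^d$ is a unit. Put $m=\ord_C(g)$ and fix $\varphi_1,\dots,\varphi_n\in\co_L$. If $\ord_\tau g(\varphi)\geq m$, then $\ord_\tau(\varphi_0-\beta)\geq m/d$ for one of the $d$ roots $\beta$ of $g(x_0,\varphi_1,\dots,\varphi_n)$. This leaves at most $d$ possibilities for $\varphi_0$ modulo $\tau^{\lceil m/d\rceil}$. Hence $\codim C\geq m/d$.
\end{proof}

To change the field $L$, and to pass to limits, we replace cylinders by polynomial maps of bounded degree. Let $E$ be a real valued extension of $\bar K$, let $S\subset H$ be finite, and let $\theta>0$ be rational. We call $P\in\co_E[\xi_0,\dots,\xi_n]^N$ {\em $(S,\theta)$-adapted} if, for each $g\in S$, all nonconstant terms of $g\circ P$ have coefficients of valuation at least $\val g(P(0))+\theta$. We write $P'$ for the Jacobian matrix.

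\begin{lemma}\label{tomap}
Let $C$ be a cylinder, $S\subseteq S'$ finite subsets of $H$, and $D\geq1$ an integer with $D\theta\geq v_C(g)$ for all $g\in S$. There is an $(S,\theta)$-adapted $P$ over $\co_\bK$, of degree at most $D$, such that
\[ \val\det P'(0)\leq a(C)+N\theta,\qquad \val g(P(0))=v_C(g)\quad(g\in S').\]
\end{lemma}

\begin{proof}
We use N\'eron's dilatations \cite[\S3.2]{blr}. Consider data of the following kind:
\begin{itemize}
\item an affine $\co_L$-scheme $Y$ with \'etale coordinates $u=(u_0,\dots,u_n):Y\to\bA^N$;
\item a morphism $q:Y\to\bA^N$ whose Jacobian determinant is $\tau^\alpha$ times a unit;
\item the inverse image $C_Y\subseteq Y(\co_L)$ of an irreducible closed subset of codimension $\codim C-\alpha$ in some $Y(\co_L/\tau^\ell)=Y(\Omega)\times\Omega^{N(\ell-1)}$, such that $q^*g$ has minimal order $\ord_C(g)$ on $C_Y$ for every $g\in H$.
\end{itemize}
We start with $Y=\bA^N$, $q=\mathrm{id}$ and $C_Y=C$. Let $V\subseteq Y_\Omega$ be the closure of the reduction of $C_Y$. By irreducibility, we may replace $Y$ by any affine open subset meeting $V$.

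Suppose that $V$ has codimension $c>0$ in $Y_\Omega$. After shrinking $Y$ and changing coordinates, $V$ is given by $\tau=u_0=\dots=u_{c-1}=0$. Let $Y'\to Y$ be the base change of the map $\bA^N\to\bA^N$ which multiplies the first $c$ coordinates by $\tau$. Then $Y'(\co_L)$ is the set of points of $Y(\co_L)$ which reduce into $V$, and it contains $C_Y$. At each level, $Y'(\co_L/\tau^\ell)$ is a trivial affine space bundle over the inverse image of $V$ in $Y(\co_L/\tau^\ell)$. So passing to $Y'$ lowers the codimension of $C_Y$ by $c$ and raises $\alpha$ by $c$.

After finitely many steps and a last shrinking, we have $V=Y_\Omega$ and $\alpha\leq\codim C$. Then $\ord_C(g)$ is the order of $q^*g$ along $Y_\Omega$. Choose a closed point of $Y_\Omega$ at which $\tau^{-\ord_C(g)}q^*g$ is a unit for all $g\in S'$, and expand $q$ along a section through this point. We obtain $Q\in\co_L[[\xi]]^N$ with
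\[ \val\det Q'(0)\leq a(C),\qquad g\circ Q\in\tau^{\ord_C(g)}\co_L[[\xi]]^\times\quad(g\in S').\]
Take $\lambda\in\bK$ of valuation $\theta$, and let $P$ be the part of degree at most $D$ of $Q(\lambda\xi)$. Since $P\equiv Q(\lambda\xi)$ modulo $\lambda^{D+1}$, it has the required properties.
\end{proof}

\begin{lemma}\label{tocylinder}
Let $P$ be $(S,\theta)$-adapted with coefficients in $\co_L$. Assume that $\det P'(0)\neq0$ and $g(P(0))\neq0$ for $g\in S$. There is a cylinder $C$ over $L$ with
\[ a(C)\leq\val\det P'(0),\qquad v_C(g)=\val g(P(0))\quad(g\in S).\]
Moreover, if $g_0,\dots,g_m\in S$ have the same degree, then for general $\varphi\in C$ the points $[g_j(\varphi)]_j$ and $[g_j(P(0))]_j$ have the same reduction in $\bP^m(\Omega)$.
\end{lemma}

\begin{proof}
This is the usual change of variables computation, cf. \cite{dl}. Let $\alpha$ be the minimal order of $\det P'$ on $\co_L^N$. Take $\ell$ larger than $2\alpha$ and than the orders of the $g(P(0))$. Let $J^\circ\subseteq J_\ell$ be the dense open set where $\det P'$ has order $\alpha$.

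Fix $\varphi\in\co_L^N$, and let $\xi$ represent a point of $J^\circ$ with $P(\xi)\equiv\varphi$ modulo $\tau^\ell$. By Hensel's lemma there is $\xi^*\equiv\xi$ modulo $\tau^{\ell-\alpha}$ with $P(\xi^*)=\varphi$. There are only finitely many possible $\xi^*$, since $\det P'(\xi^*)\neq0$. As $2(\ell-\alpha)\geq\ell$, we have $P'(\xi^*)(\xi-\xi^*)\equiv0$ modulo $\tau^\ell$. By the Smith normal form, the kernel of $P'(\xi^*)$ on $J_\ell$ has dimension $\alpha$. So the fibres of $P$ on $J^\circ$ have dimension at most $\alpha$, and $P(J_\ell)$ has codimension at most $\alpha$.

Let $C$ be the closure in $J_\ell$ of the set of points $[c]P(\xi)$ with $c\in\Omega^\times$. A general point of $C$ is of this form. The remaining assertions follow because $g(P(\xi))/g(P(0))\equiv1$ modulo $\tau$ for $g\in S$.
\end{proof}

\section{\bf Construction of the invariant valuation}\label{construction}

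\subsection{Fusion of two cylinders} For a perfect $\Omega$-algebra $\Lambda$ with a given element $s$, put
\[ B(\Lambda)=W_L(\Lambda)[t]/(t(t-[s])-\tau),\qquad t'=t-[s].\]
This ring is free over $W_L(\Lambda)$ with basis $1,t$. Since $tt'=\tau$, the elements $t$ and $t'$ are nonzerodivisors, and $B(\Lambda)/t=B(\Lambda)/t'=\Lambda$. Each $x\in B(\Lambda)$ thus has unique {\em $t$-digits} $c_i\in\Lambda$, such that $x\equiv\sum_{i<m}[c_i]t^i$ modulo $t^m$ for all $m$. Likewise it has $t'$-digits. Both are functorial in $(\Lambda,s)$.

If $s$ is a unit, then $t$ and $t'$ are comaximal. In this case
\begin{equation}\label{split}
B(\Lambda)/\tau^\ell=B(\Lambda)/t^\ell\times B(\Lambda)/t'^\ell=W_L(\Lambda)/\tau^\ell\times W_L(\Lambda)/\tau^\ell,
\end{equation}
as one sees on graded pieces. If instead $\Lambda=\Omega$ and $s=0$, then $B(\Omega)$ is the ring of integers of $L(\sqrt\tau)$, with uniformizer $t=t'$.

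Let $F$ be an algebraic closure of $\Omega((s))$, with valuation $\nu$ such that $\nu(s)=1$, and put $B=B(\co_F)$. An element $\Phi\in B^N$ has two images $\Phi_1,\Phi_2\in(W_L(F)/\tau^\ell)^N$ by (\ref{split}). It also has a reduction $\bar\Phi\in B(\Omega)^N$.

\begin{lemma}\label{fusion}
Let $C_1,C_2$ be cylinders of level $\ell$ over $L$. There is a cylinder $C$ of level $2\ell$ over $L(\sqrt\tau)$ with the following properties.
\begin{enumerate}
\item $a(C)=\frac12(a(C_1)+a(C_2))$.
\item Given dense open subsets $U_1,U_2,U_0$ of $C_1,C_2,C$ at these levels, there is $\Phi\in B^N$ with $\Phi_1\in U_1(F)$, $\Phi_2\in U_2(F)$ and $\bar\Phi\in U_0$.
\item Let $g\in H$ satisfy $m_i:=\ord_{C_i}(g)\leq\ell$ for $i=1,2$. Then $g(\Phi)\in t^{m_1}t'^{m_2}B$ for every $\Phi$ as in (2), and
\[ v_C(g)\geq\tfrac12(v_{C_1}(g)+v_{C_2}(g)).\]
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $(\Lambda,s)\mapsto(B(\Lambda)/\tau^\ell)^N$ is a perfect affine space of relative dimension $2N\ell$ over the perfect $s$-line. Over $s\neq0$ it contains $C_1\times C_2\times\mathbb G_m$, by (\ref{split}). Let $V$ be the closure of this set. It is irreducible and stable under the scalars $[c]$, so it contains the zero section. By the principal ideal theorem, every component of $V\cap\{s=0\}$ has dimension $\dim C_1+\dim C_2$. Let $C$ be one of them. It is a cylinder over $L(\sqrt\tau)$ of codimension $\codim C_1+\codim C_2$. The ramification index is now $2e$, which gives (1).

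For (2), choose an irreducible curve in $V$ which passes through a point of $U_0$ and meets $U_1\times U_2\times\mathbb G_m$. A branch of the curve at that point gives an $\co_F$-point of $V$. Lift it to $B^N$.

For (3), the first $m_1$ of the $t$-digits of $g(\Phi)$ vanish in $F$, hence in $\co_F$. So $g(\Phi)=t^{m_1}x$ with $x\in B$. In $B(F)$ the element $t$ is invertible modulo $t'$, so the first $m_2$ of the $t'$-digits of $x$ vanish as well. This proves the divisibility. It follows that $g(\bar\Phi)$ has order at least $m_1+m_2$. Since $U_0$ is arbitrary and $m_1+m_2\leq2\ell$, we get $\ord_C(g)\geq m_1+m_2$.
\end{proof}

\subsection{The extremal valuation} Give $\br_{\geq0}^H\times\br$ the product topology. Let $\cD$ be the closure of the set of pairs $(\mu,a)$ such that $\mu\leq v_C$ and $a\geq a(C)$ for some cylinder $C$. It is stable under $G$. By Lemma \ref{bound}, its intersection with $\{a\leq a_1\}$ is compact for every $a_1$.

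\begin{lemma}\label{convex}
The set $\cD$ is convex.
\end{lemma}

\begin{proof}
Take two cylinders, a finite set $S\subset H$ and a rational $\theta>0$. By Lemmas \ref{tomap} and \ref{tocylinder} we can replace them by cylinders over one field $L$, without changing their values on $S$ and increasing $a$ by at most $N\theta$. Apply Lemma \ref{fusion} at a large level, and let $S$ grow and $\theta$ tend to $0$. This shows that $\cD$ contains the midpoint of any two of the pairs which define it. Since $\cD$ is the closure of these pairs, it is convex.
\end{proof}

There are pairs $(\mu,a)\in\cD$ with $\mu(f_i)\geq M$ for all $i$, coming from $C=\pi^j\co_L^N$ with $j\geq M$. By compactness there is a least value $a_0$ of $a$ among them. The set
\[ \cP=\{\mu:\ (\mu,a_0)\in\cD,\ \mu(f_i)\geq M\text{ for all }i\}\]
is nonempty, compact, convex and $G$-stable.

For $\mu\in\cP$ let $\mu^\natural(g)$ be the mean of $\mu$ over the finite orbit $Gg$. On each finite subset of $H$, the function $\mu^\natural$ agrees with a convex combination of translates of $\mu$. Hence $\mu^\natural\in\cP$. The $G$-invariant elements of $\cP$ therefore form a nonempty compact set. By Zorn's lemma, this set has an element $v$ which is maximal for the pointwise order. We fix such a $v$.

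It is maximal in all of $\cP$. Indeed, if $\mu\in\cP$ and $\mu\geq v$, then $\mu^\natural\geq v$, so $\mu^\natural=v$. The nonnegative function $\mu-v$ then has mean $0$ on every orbit, so $\mu=v$.

For a finite set $S\subset H$ and $0<\eta\leq1$, we call a cylinder $C$ {\em $(S,\eta)$-admissible} if
\[ a(C)\leq a_0+\eta,\qquad v_C(g)\geq v(g)-\eta\quad(g\in S).\]
Such cylinders exist because $(v,a_0)\in\cD$. The maximality of $v$ turns these lower bounds into upper bounds.

\begin{lemma}\label{stable}
For every finite $S_0\subset H$ and $\epsilon>0$, there are $S\supseteq S_0$ and $\eta\leq\epsilon$ such that every $(S,\eta)$-admissible cylinder satisfies $|v_C-v|\leq\epsilon$ on $S_0$. In particular $v$ is a valuation.
\end{lemma}

\begin{proof}
Otherwise choose a counterexample $C$ for each $(S,\eta)$. As $S$ grows and $\eta\to0$, the net $v_C$ has a cluster point $\mu$ by Lemma \ref{bound}. Then $\mu\geq v$, $\mu\in\cP$ and $\mu\neq v$, a contradiction. Thus $v$ is a pointwise limit of valuations.
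\end{proof}

\begin{lemma}\label{vertex}
We have $\min_iv(x_i)=0$.
\end{lemma}

\begin{proof}
Put $b=\min_iv(x_i)$. Let $C$ be $(S,\eta)$-admissible, where $S$ contains the $x_i$ and the $f_i$. Put $j=\min_i\ord_C(x_i)$, so that $j/e\geq b-\eta$. Then $C'=\tau^{-j}C$ is a cylinder with
\[ \codim C'=\codim C-Nj,\qquad \ord_{C'}(f_i)=\ord_C(f_i)-d_ij.\]
On $C'$, the condition $\ord_\tau f_i(\varphi)\geq\ord_C(f_i)$ is the vanishing of $d_ij$ digits. These conditions hold at $0$ and are stable under scalars. An irreducible component $C''$ of the locus where they all hold is thus a cylinder with $v_{C''}(f_i)\geq M-\eta$ and
\[ a(C'')\leq a(C)-\Big(N-\sum d_i\Big)\frac je\leq a_0-b+2\eta.\]
Here we used $N-\sum d_i\geq1$. Letting $\eta\to0$, we find $(\mu,a_0-b)\in\cD$ with $\mu(f_i)\geq M$ for all $i$. Hence $b=0$ by the choice of $a_0$.
\end{proof}

This gives parts (1) and (2) of Proposition \ref{valuation}.

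\section{\bf Construction of the rational curves}\label{chains}

We first treat a centre of $v$, and then deduce the result for an arbitrary model.

\subsection{The case of a centre} Fix $g_0,\dots,g_m\in H$ of the same degree, and put $Z=Z_v(g)$ and $\gamma=\min_jv(g_j)$. We say that a cylinder $C$ {\em lies over} $z\in\bP^m(\Omega)$ if $[g_j(\varphi)]_j$ reduces to $z$ for general $\varphi\in C$.

\subsubsection{Cylinders over general points} We use the following consequence of quantifier elimination for algebraically closed valued fields \cite[\S2.1]{hhm}. Suppose that a formula in the language of valued fields, with parameters in $\bar K$, defines a set of points of $\bP^m$ over the residue field. Then there is a constructible set $T\subseteq\bP^m_{\bar k}$ such that, in every algebraically closed valued extension of $\bar K$ with residue field $\kappa$, the formula defines $T(\kappa)$.

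\begin{lemma}\label{generic}
Let $S\subset H$ be a finite set containing the $g_j$, and let $0<\eta\leq1$. There is a dense open $U\subseteq Z$ such that, for all $z_1,z_2\in U(\Omega)$, there are $(S,\eta)$-admissible cylinders $C_1,C_2$ over one field $L$ which lie over $z_1,z_2$.
\end{lemma}

\begin{proof}
Choose rational numbers $\theta>0$, $a_1$, and $b_h,b_h'$ for $h\in S$, with
\[ a_0+(N+1)\theta\leq a_1\leq a_0+\eta,\qquad v(h)-\eta\leq b_h<v(h)<b_h'.\]
Choose $D$ with $D\theta\geq b_h'$ for all $h\in S$. For a real valued extension $E$ of $\bar K$, let $\cT(E)$ be the set of $(S,\theta)$-adapted $P$ over $\co_E$, of degree at most $D$, such that
\[ \val\det P'(0)\leq a_1,\qquad b_h\leq\val h(P(0))\leq b_h'\quad(h\in S).\]
These are finitely many non-strict valuation inequalities on the coefficients of $P$. Let $T\subseteq\bP^m_{\bar k}$ be the constructible set which describes the reductions of the points $[g_j(P(0))]_j$ for $P\in\cT(E)$ and $E$ algebraically closed.

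By Lemmas \ref{stable} and \ref{tomap}, there is a net $P_\iota\in\cT(\bK)$ with $\val h(P_\iota(0))\to v(h)$ for every $h\in H$. Note that $D$ stays fixed. Let $A$ be the polynomial ring over $\co_{\bar K}$ on the coefficients of a map of degree at most $D$. Each $P_\iota$ gives a semivaluation $A\to[0,\infty]$. By compactness these have a cluster point, which is again a semivaluation extending $\val$. It comes from an algebraically closed real valued field $E$ and some $P\in\cT(E)$ with
\[ \val h(P(0))=v(h)\quad\text{for all }h\in H.\]
By the definition of the centre, the reduction of $[g_j(P(0))]_j$ lies over the generic point of $Z$. So $T$ contains a dense open subset $U$ of $Z$.

Any $z_1,z_2\in U(\Omega)$ therefore come from maps $P_1,P_2\in\cT(\bK)$. Apply Lemma \ref{tocylinder} over a field $L$ containing the coefficients of both.
\end{proof}

\subsubsection{Initial forms} We need Gauss valuations on $B$, like those on rings of Witt vectors in \cite[Ch.~1]{ff}. Fix a compatible system of powers $s^q\in F$, $q\in\bq$. Let $\rho\geq1$ be rational. For $x\in B$ with $t$-digits $c_i$, put
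\[ w_\rho(x)=\min_i(\nu(c_i)+i\rho).\]
If $\alpha\in\bq$ and $w_\rho(x)\geq\alpha$, put
\[ \ini^\alpha_\rho(x)=\sum_i\overline{s^{i\rho-\alpha}c_i}\,\zeta^i\in\Omega[\zeta].\]
Define $w'_\rho$ and $\ini'^{\,\alpha}_\rho$ in the same way from the $t'$-digits.

\begin{lemma}\label{initial}
The sets $\{w_\rho\geq\alpha\}$ form a multiplicative filtration of $B$ by ideals. The maps $\ini^\alpha_\rho$ are additive, and
\[ \ini_\rho^{\alpha+\beta}(xy)=\ini_\rho^\alpha(x)\ini_\rho^\beta(y).\]
In particular $w_\rho(xy)=w_\rho(x)+w_\rho(y)$. The same holds with primes. Moreover $w_1=w_1'$, and $\ini_1^\alpha(x)(\zeta)=\ini'^{\,\alpha}_1(x)(\zeta-1)$.
\end{lemma}

\begin{proof}
Let $I^\alpha$ be the ideal generated by the $[c]t^i$ with $\nu(c)+i\rho\geq\alpha$. These ideals form a multiplicative filtration. We have $I^\alpha=B$ for $\alpha\leq0$, and $I^\alpha=[s^\alpha]B+tI^{\alpha-\rho}$ for $\alpha>0$. Since $t$ is a nonzerodivisor and $B/t=\co_F$ is a domain, an element $[c_0]+tx_1$ lies in $I^\alpha$ if and only if $\nu(c_0)\geq\alpha$ and $x_1\in I^{\alpha-\rho}$. By induction, $I^\alpha=\{w_\rho\geq\alpha\}$.

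Put $I^{>\alpha}=\bigcup_{\beta>\alpha}I^\beta$. For $\alpha\geq0$ consider the map
\[ \sum_{i\rho\leq\alpha}b_i\zeta^i\longmapsto\sum_i[b_is^{\alpha-i\rho}]t^i\in I^\alpha/I^{>\alpha}\qquad(b_i\in\Omega).\]
It is additive because $[b]+[b']-[b+b']\in tB$, and it is injective by the description of $I^\alpha$ by digits. It sends $\ini^\alpha_\rho(x)$ to the class of $x$, because $[c]-[\bar c]\in I^{>0}$ for $c\in\co_F$. These maps are compatible with products. This proves the first assertions, and the proof with primes is the same.

For $\rho=1$ the two filtrations agree, since $t-t'=[s]$. The last formula follows from $\ini_1^1(t')=\zeta-1$.
\end{proof}

Note that $w_\rho(t)=w_\rho'(t')=\rho$ and $w_\rho(t')=w_\rho'(t)=1$.

\begin{proof}[Proof of Proposition \ref{valuation}(3)]
Let $h_1,\dots,h_q\in R^{ur}[y]$ be forms, of degrees $\delta_l$, which lift generators of the ideal of $Z$. Choose $\epsilon>0$ with
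\begin{equation}\label{gap}
v(h_l(g))-\epsilon>\delta_l(\gamma+3\epsilon)\quad\text{for all }l.
\end{equation}
Let $S_0$ consist of the $g_j$ and the nonzero $h_l(g)$. Take $(S,\eta)$ as in Lemma \ref{stable} and then $U$ as in Lemma \ref{generic}. We shall join any two points $z_1,z_2\in U(\Omega)$ by a chain of rational curves in $Z_\Omega$.

Let $C_1,C_2$ be $(S,\eta)$-admissible cylinders over $L$ lying over $z_1,z_2$. Choose a level $\ell$ larger than $\ord_{C_i}(h)$ and $e(v(h)+\epsilon)$ for all $h\in S$. The cylinder $C$ of Lemma \ref{fusion} is again $(S,\eta)$-admissible. So Lemma \ref{stable} gives
\[ \ord_C(h)\leq2e(v(h)+\epsilon)<2\ell\qquad(h\in S_0).\]
Let $U_0\subseteq C$ be the open set where every $h\in S_0$ has order $\ord_C(h)$. For $i=1,2$, let $U_i\subseteq C_i$ be a dense open set where the $g_j$ have their minimal orders and $[g_j(\varphi)]_j$ reduces to $z_i$. Take $\Phi\in B^N$ as in Lemma \ref{fusion}(2).

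Let $w$ be $w_\rho$ or $w_\rho'$, for a rational $\rho\geq1$. We claim that
\begin{equation}\label{estimate}
v(h)-\epsilon\leq\frac{w(h(\Phi))}{e(\rho+1)}\leq v(h)+3\epsilon\qquad(h\in S_0).
\end{equation}
Put $m_0=e(v(h)-\epsilon)$ and $m_i=\ord_{C_i}(h)\geq m_0$. Write $h(\Phi)=t^{m_1}t'^{m_2}x$. Since $w(t)+w(t')=\rho+1$, the lower bound is clear. The image of $x$ in $B(\Omega)$ has order $m_3=\ord_C(h)-m_1-m_2$. So the $t$-digit and the $t'$-digit of $x$ with index $m_3$ are units, and $w(x)\leq m_3\rho$. As $w(t),w(t')\leq\rho$, we get
\[ w(h(\Phi))\leq m_0(\rho+1)+(\ord_C(h)-2m_0)\rho\leq m_0(\rho+1)+4e\epsilon\rho.\]
This proves (\ref{estimate}).

Now let $\alpha=\min_jw_\rho(g_j(\Phi))$. The polynomials $\ini_\rho^\alpha(g_j(\Phi))$ are not all zero, so they define a morphism
\[ \psi_\rho:\bP^1_\Omega\to\bP^m_\Omega.\]
By (\ref{gap}) and (\ref{estimate}) we have $w_\rho(h_l(g(\Phi)))>\delta_l\alpha$. By Lemma \ref{initial}, the reduction of $h_l$ vanishes on the image of $\psi_\rho$. Hence $\psi_\rho$ maps into $Z_\Omega$. The same holds for the morphisms $\psi_\rho'$ defined by the $t'$-digits, and $\psi_1$ and $\psi_1'$ have the same image.

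It remains to read off a chain from the Newton polygon. Let $c_i\in\co_F^{m+1}$ be the vector of $t$-digits of index $i$ of the $g_j(\Phi)$, and let $\nu(c_i)$ be the least valuation of its entries. If $c_i\neq0$, let $\bar c_i\in\bP^m(\Omega)$ be the reduction of the corresponding point. Then $\psi_\rho(0)=\bar c_i$ and $\psi_\rho(\infty)=\bar c_{i'}$, where $i$ and $i'$ are the least and the greatest index at which $\nu(c_i)+i\rho$ is minimal.

This minimum is a concave piecewise linear function of $\rho\geq1$, with finitely many rational breaks $\rho_1<\dots<\rho_b$ in $(1,\infty)$. Put $\rho_0=1$. Between $\rho_j$ and $\rho_{j+1}$ the minimizing index is unique, so
\[ \psi_{\rho_j}(0)=\psi_{\rho_{j+1}}(\infty).\]
Also $\psi_{\rho_b}(0)=\bar c_{i_0}$, where $i_0$ is the first index with $c_{i_0}\neq0$. In $B(F)/t^\ell$ we have $\tau=t't$ with $t'$ a unit. So $c_{i_0}$ is proportional to the first nonzero vector of digits of the $g_j(\Phi_1)$, and this vector represents $z_1$.

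Thus the images of $\psi_{\rho_0},\dots,\psi_{\rho_b}$ join $z_1$ to the image of $\psi_1$ inside $Z_\Omega$. In the same way $z_2$ is joined to the image of $\psi_1'$. These two images are equal, so $z_1$ and $z_2$ are joined.
\end{proof}

\subsection{General case}\label{general} We now return to an arbitrary $R$ and $\cX$.

\begin{proof}[Proof of Theorem \ref{main}]
There is an extension $R\to R'$ of discrete valuation rings such that $R'$ is complete and its residue field $k'$ is the perfect closure of $k$. The map $\cX_{k'}\to\cX_k$ is a universal homeomorphism, and corresponding closed subvarieties have the same reduced base change to $\bar k$. So we may assume that $R$ is complete and $k$ is perfect. We may also assume that the $f_i$ are nonzero and have coefficients in $R$.

Let $\bar X$ be the closure of $X$ in $\bP^n_R$. The closure of the graph of $X\to\cX$ is proper over $\bar X$, and is an isomorphism over $X$. By \cite[I.5.7.12]{rg}, it is dominated by the blow-up $\cY$ of $\bar X$ in an ideal containing some $\pi^b$. Choose forms of one degree which generate this ideal, and include among them $\pi^b$ times the powers of the $x_i$ of that degree. After a Segre embedding we obtain nonzero forms $g_0,\dots,g_m\in R[x]$ of one degree $\delta\geq1$, including all $\pi^bx_i^\delta$, such that $\cY$ is the closure of $g(X)$ in $\bP^m_R$. By construction there is a morphism $\cY\to\cX$.

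Let $h_1,\dots,h_q\in R[y]$ be forms of positive degrees $\delta_l$ whose zero set is $\cY$. The $h_l(g)$ vanish on $X$. By the Nullstellensatz, after replacing the $h_l$ by powers, there is $c\geq0$ with
\[ \pi^ch_l(g)\in(f_1,\dots,f_r)R[x]\quad\text{for all }l.\]
Take $v$ as in Proposition \ref{valuation}, with $M>c+b\delta_l$ for all $l$. By part (2) we have $\gamma=\min_jv(g_j)\leq b$ and
\[ v(h_l(g))\geq M-c>\delta_l\gamma.\]
Hence $Z_v(g)\subseteq\cY_{\bar k}$. By part (1) this centre is $G$-stable, so it descends to a geometrically irreducible closed subvariety $Z\subseteq\cY_k$.

Let $Z'\subseteq\bP^{m'}_{\bar k}$ be a projective variety rationally dominated by $Z_v(g)$. The rational map is given by forms of one positive degree $\delta'$, not all vanishing on $Z_v(g)$. Lift them to forms $q_j\in R^{ur}[y]$ and put $g_j'=q_j(g)$. Then $\min_jv(g_j')=\delta'\gamma$. After omitting the coordinates with $g_j'=0$, which vanish on $Z'$, the definition of the centre gives $Z'=Z_v(g')$. So $Z'$ is rationally chain connected by part (3).

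Thus $Z$ is birationally chain connected. So is its image in $\cX_k$, which is closed and geometrically irreducible.
\end{proof}

\begin{rem}\label{example}\normalfont
The special fibre need not contain a separably rationally connected subvariety, even if $k$ is perfect and $X$ is a smooth cubic surface. Let $p\geq5$, let $k$ be the perfect closure of $\bar{\mathbb F}_p(a,b,c)$, and let
\[ Y:\quad x_0^3+ax_1^3+bx_2^3+cx_3^3=0.\]
Every closed point of $Y$ has degree divisible by $3$. Indeed, on an extension of degree prime to $3$, the lexicographic valuation in $a,b,c$ has a prolongation with ramification index prime to $3$. The nonzero terms of the equation then have distinct values.

Let $Y^{(p)}$ be the Frobenius twist, and let $Y_1\to Y^{(p)}$ be obtained by taking the $p$-th root of a general section of $\mathcal L^{\otimes p}$, for $\mathcal L$ sufficiently ample. The critical points of the section are nondegenerate, so $Y_1$ has only $A_{p-1}$ singularities. Its canonical sheaf is the pullback of $\omega_{Y^{(p)}}\otimes\mathcal L^{\otimes(p-1)}$, cf. \cite[V.5]{kol96}. Hence $Y_1$ is of general type, and it is not separably rationally connected. The Frobenius of $Y$ factors through a finite universal homeomorphism $Y\to Y_1$. So $Y_1$ has no point of degree $1$ or $2$, and therefore no geometrically rational curve.

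Finally, let $R=k[[\pi]]$, and let $\cX$ be the relative spectrum over $(Y_1)_R$ of the coherent algebra $\co_{(Y_1)_R}+\pi\co_{Y_R}$. It is a flat projective model of $Y_K$ with reduced special fibre $Y_1$. This model is not normal, and we do not know an example with a normal model.
\end{rem}

\begin{rem}\normalfont
The hypothesis on the degrees enters only in Lemma \ref{vertex}, where it keeps $v$ away from the vertex of the cone. Two difficulties remain in Question \ref{question}. First, the cone over a general Fano variety is not a complete intersection, and counting its equations no longer gives the inequality in that lemma. Second, the curves $\psi_\rho$ are not known to be free, so we cannot smooth the chains to irreducible rational curves.
\end{rem}

\end{document}
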